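\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}

\begin{document}

\noindent\textbf{The multidimensional thin film equation with partial wetting: classical solvability for $C^1$ droplets and all mobility exponents $0<n<3$.}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the free boundary problem for the thin film equation with a prescribed nonzero contact angle has a unique local in time solution in every dimension and for every mobility exponent $0<n<3$. The initial droplet need only belong to the scale-critical class $C^1$. The free boundary becomes smooth at once, and it is real analytic if the contact angle is. For a constant contact angle, droplets that are $C^1$-close to an equilibrium exist for all time and converge exponentially to an equilibrium. The range of $n$ is sharp: for $n\ge3$ the free boundary cannot move.
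\end{abstract}

\section{Introduction.}\label{s1}

This paper deals with classical solutions of the thin film equation with mobility $h^n$ and a prescribed nonzero contact angle. Nearly all earlier work on this problem concerns one space variable. There, weak solutions were constructed by Otto \cite{O} for $n=1$, and by Bertsch, Giacomelli and Karali \cite{BGK} for $0<n<3$. Well-posedness near a wedge and for short times is due to Kn\"upfer \cite{K1} for $n=2$, to Kn\"upfer and Masmoudi \cite{KM} for $n=1$, and to Kn\"upfer \cite{K2} for $0<n<14/5$ with finitely many exceptions. Taranets and Chugunova \cite{TC} recently proved uniqueness in a class of weak solutions described by their behaviour at the contact points. For $n=1$, relaxation to a wedge was studied in \cite{E}, and relaxation of global smooth solutions to a droplet in \cite{MMT}.

In several variables, the only well-posedness theorem for partial wetting known to us is that of Degtyarev \cite{D}, which is our starting point. It treats $n=2$, an initial domain of class $C^{7+\gamma}$, and initial data in a weighted H\"older space of order $4+\gamma$. It gives a local solution whose free boundary is of class $C^{2+\gamma/2,1+\gamma/4}$. For zero contact angle there are multidimensional results by John \cite{J} and Seis \cite{Se} for $n=1$, and by Gnann and Petrache \cite{GP} for $n=2$.

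We now state the problem. Let $N\ge1$, $n>0$, $\beta\ge0$ and
\[
M(h)=h^n+\beta h^3 .
\]
The power law is $\beta=0$, and $N=n=2$, $\beta>0$ is the lubrication model with Navier slip. For a function $h(y,t)\geq 0$ put $\Omega_t=\{h(\cdot,t)>0\}$, $\Gamma_t=\partial\Omega_t$, $Q=\{h>0,\ t>0\}$ and $S=\bigcup_{t>0}\Gamma_t\times\{t\}$. We require
\begin{gather}
h_t+\nabla\cdot(M(h)\nabla\Delta h)=0\quad\text{in }Q,\label{1.1}\\
h=0,\quad|\nabla h|=g(y,t)\quad\text{on }S,\qquad h(\cdot,0)=h_0 .\label{1.2}
\end{gather}
Here $g>0$ is given on $\R^N\times[0,\infty)$ and has finite $C^2$ norm. We also require that no mass cross $S$, that is,
\begin{equation}\label{1.3}
\iint_Q\big(h\varphi_t+M(h)\nabla\Delta h\cdot\nabla\varphi\big)\,dy\,dt=0,\qquad\varphi\in C_c^\infty(\R^N\times(0,T)).
\end{equation}

Let $\mathcal E$ be the set of functions $\tilde h\in C^1(\R^N)$ that are positive somewhere, equal a negative constant outside a compact set, and have $\nabla\tilde h\neq0$ on $\{\tilde h=0\}$. We call $h=\max(\tilde h,0)$ a \emph{droplet} and $\tilde h$ an \emph{extension} of $h$. Thus a droplet is a positive $C^1$ function on a bounded $C^1$ set that vanishes on the boundary with nonzero slope.

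A \emph{solution} on $[0,T]$ is a family of droplets $h(\cdot,t)$ with the following properties. It has extensions that depend continuously on $t\in[0,T]$ in $C^1(\R^N)$. The derivatives $h_t$ and $D^kh$, $k\le4$, are continuous in $Q$. Relations \eqref{1.1}--\eqref{1.3} hold. Finally, for some $\alpha>\max(0,1-n)$ and every $s>0$,
\begin{equation}\label{1.4}
|D^2h|\le C_s\,h^{\alpha-1}\quad\text{in }Q\cap\{t\ge s\}.
\end{equation}
By Lemma \ref{Lint} below, \eqref{1.4} makes the flux in \eqref{1.3} integrable. On $S$ we denote by $V$ the velocity of $\Gamma_t$ in the direction of the inner normal.

\begin{theorem}\label{T1}
Let $N\ge1$, $0<n<3$, $\beta\geq0$, and let $h_0$ be a droplet with $|\nabla h_0|=g(\cdot,0)$ on $\Gamma_0$.

(a) Problem \eqref{1.1}--\eqref{1.3} has a unique solution on a maximal interval $[0,T^*)$, $T^*>0$. On every $[0,T]\subset[0,T^*)$ it satisfies \eqref{1.4} for all $\alpha<\min(1,3-n)$. If $T^*<\infty$, there is no sequence $t_k\to T^*$ along which extensions of $h(\cdot,t_k)$ converge in $C^1(\R^N)$ to an element of $\mathcal E$.

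(b) For $t>0$ and these $\alpha>0$, $\Gamma_t$ is of class $C^{2+\alpha}$, and $V$ is locally of class $C^{1+\alpha}$ in space and $C^{(1+\alpha)/(4-n)}$ in time. If $g\in C^{k+1}$, $1\le k\le\infty$, then $S$ is a hypersurface of class $C^k$ in space-time. If $g$ is real analytic, so is $S$.

(c) If $g\in C^\infty$, then at every point of $S$
\begin{equation}\label{1.5}
V=\lim\ \frac{M(h)}{h}\,\nabla\Delta h\cdot\frac{\nabla h}{|\nabla h|},
\end{equation}
the limit being taken from $Q$.
\end{theorem}

The condition on $|\nabla h_0|$ is necessary for a solution that is continuous in $C^1$. The class $C^1$ is critical, because the scaling
\begin{equation}\label{1.6}
h\mapsto\delta^{-1}h(\delta y,\delta^{4-n}t),\qquad g\mapsto g(\delta y,\delta^{4-n}t),\qquad\beta\mapsto\delta^{3-n}\beta
\end{equation}
preserves both the problem and $\sup|\nabla h|$. For $g\equiv1$ the caps
\[
h_{R,y_0}(y)=\frac{1}{2R}\max\big(R^2-|y-y_0|^2,0\big)
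\]
are stationary solutions.

\begin{theorem}\label{T2}
Let $N\geq 1$, $0<n<3$, $\beta\geq0$, $g\equiv1$, and fix a smooth extension $\tilde h_R$ of $h_{R,0}$. There are $\varepsilon,c,C>0$ with the following property. If $h_0$ is as in Theorem \ref{T1} and has an extension with $\|\tilde h_0-\tilde h_R\|_{C^1}\le\varepsilon$, then $T^*=\infty$. Moreover, there is a cap $h_{R',y'}$ with the same volume as $h_0$ such that, for suitable extensions,
\[
\|\tilde h(\cdot,t)-\tilde h_{R',y'}\|_{C^1(\R^N)}\le Ce^{-ct}.
\]
\end{theorem}

The third theorem is a form of the no-slip paradox of Huh and Scriven \cite{HS}.

\begin{theorem}\label{T3}
If $n\ge3$ and $\beta=0$, every solution has $\Gamma_t=\Gamma_0$ for all $t$.
\end{theorem}

Hence, for $n\ge3$ and $N\ge2$, a rough free boundary is never smoothed and a nonspherical one never becomes a sphere. So neither Theorem \ref{T1} nor Theorem \ref{T2} extends to any $n\geq3$.

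The solution of \cite{D} has $D^2h=O(|\ln h|)$ and flux $O(h)$. It is therefore a solution in the above sense and coincides with ours. We do not reprove the estimate of \cite{D} up to $t=0$ for smooth data, and we claim no uniqueness without \eqref{1.4}.

The method is to avoid any expansion of the solution at the free boundary. We keep the equation in divergence form and measure only $1+\alpha$ derivatives up to the boundary, so that one argument covers all $n$. Several ideas are borrowed. Scale-invariant norms for Lipschitz data come from Koch and Lamm \cite{KL}, and were used for the thin film equation in \cite{J,Se}. The linear estimate follows from a Liouville theorem by Simon's scaling argument \cite{Si}, and linear solvability from the Laplace transform; this is also the plan of \cite{D,DL} for $n=2$. Smoothness is obtained by Angenent's parameter trick \cite{A}. The last step in the proof of Theorem \ref{T2} is a discrete form of the generalized principle of linearized stability \cite{PSZ}.

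Section \ref{s2} introduces the weighted spaces and collects interior estimates. In Section \ref{s3} the problem is moved to a fixed domain, and in Section \ref{s4} it is linearised. Section \ref{s5} contains the Liouville theorem, and Section \ref{s6} the linear theory. The main theorems are proved in Sections \ref{s7} and \ref{s8}.

\section{Auxiliary assertions.}\label{s2}

Except in Lemma \ref{Lint} and Theorem \ref{T3}, we assume $0<n<3$. We put $m=4-n$ and fix
\begin{equation}\label{2.1}
\max(0,1-n)<\alpha<\min(1,3-n).
\end{equation}
Then $n+\alpha>1$, $1+\alpha<m$ and $\alpha/m<1/2$.

Let $\Lambda\ge\max(1,\|g\|_{C^2})$. A function $\rho\in\mathcal E\cap C^\infty$ is called \emph{$\Lambda$-regular} if
\[
|D^k\rho|\le\Lambda\ \ (1\le k\le8),\qquad|\nabla\rho|\ge\Lambda^{-1}\ \text{ on }\{|\rho|\le\Lambda^{-1}\},\qquad\beta(1+\max\rho)^{3-n}\le\Lambda .
\]
Fix such a $\rho$. Put $G=\{\rho>0\}$ and $\Sigma=\partial G$, and let $\nu$ be the inner normal. Near $\Sigma$ the function $\rho$ is comparable to the distance to $\Sigma$, and $\rho^n\le M(\rho)\le(1+\Lambda)\rho^n$ in $G$. Unless stated otherwise, constants depend only on $N,n,\alpha,\Lambda$. In particular they do not depend on the size of $G$.

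For $P=(x,t)\in G\times(0,T]$ define
\[
\ell=\max\big(t^{1/m},(t\rho^n)^{1/4}\big),\qquad r=\min(\rho,\ell),\qquad\omega=(r/\ell)^\alpha .
\]
In the \emph{layer} $\rho\le t^{1/m}$ we have $r=\rho$ and $\omega=(\rho t^{-1/m})^\alpha$. Outside it, $r=\ell=(t\rho^n)^{1/4}$ and $\omega=1$. We put $\ell_T=\sup_G\ell(\cdot,T)$ and always assume that $\ell_T$ is small in terms of $\Lambda$. With $\kappa=1/(4\Lambda)$ let
\[
W(P)=B_{\kappa r}(x)\times(t-\kappa^4r^4\rho^{-n},t],
\]
and let $W'(P)$ be the same cylinder with $2\kappa$ in place of $\kappa$. On $W'(P)$ each of $\rho,t,\ell,r,\omega$ is comparable to its value at $P$.

Let $|f|_P$ be the $C^{1/2,1/8}$ norm of $f$ on $W(P)$ after $W(P)$ has been rescaled to the unit cylinder, and let $\langle f\rangle_P=|f|_P+r|\nabla f|_P$. The Banach spaces $\X_T$ and $\Y_T$ are defined by the norms
\begin{gather*}
\|u\|_{\X_T}=\sup|u|+\sup|\nabla u|+[u]_T,\qquad\|F\|_{\Y_T}=\sup_P\frac{r^2\langle F\rangle_P}{\omega\rho^n},\\
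[u]_T=\sup_P\frac1{\omega}\Big(\sum_{k=2}^4r^{k-1}|D^ku|_P+r^3\rho^{-n}|u_t|_P\Big).
\end{gather*}
By interpolation on $W(P)$,
\begin{equation}\label{2.2}
\langle u\rangle_P+\langle\nabla u\rangle_P+\omega^{-1}\big(r\langle D^2u\rangle_P+r^2\langle D^3u\rangle_P\big)\le C\|u\|_{\X_T}.
\end{equation}
The Banach algebra $\Z_T$ of functions on $\Sigma\times(0,T]$ has the norm
\[
\|\psi\|_{\Z_T}=\sup|\psi|+\sup\frac{t^{\alpha/m}|\psi(x,t)-\psi(x',t')|}{(|x-x'|+|t-t'|^{1/m})^\alpha},
\]
where the second supremum is over $t/2\le t'\le t$ and $|x-x'|\le t^{1/m}$.

\begin{lemma}\label{Ltr}
Let $u\in\X_T$ and $t/2\le t'\le t$. If $\rho(x)$, $\rho(x')$ and $|x-x'|$ are at most $t^{1/m}$, then
\begin{gather}
|\nabla u(x,t)-\nabla u(x',t')|\le C[u]_T\,t^{-\alpha/m}\big(|x-x'|+|t-t'|^{1/m}\big)^\alpha,\label{2.3}\\
|u(x,t)-u(x,t')|\le C[u]_T\,t^{-\alpha/m}|t-t'|^{(1+\alpha)/m}.\label{2.4}
\end{gather}
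Moreover, $u$ has a Lipschitz trace at $t=0$, and
\begin{gather}
|u(x,t)-u(x,0)|\le C[u]_T\,\ell(x,t)\quad\text{in }G\times(0,T],\label{2.5}\\
\|\nabla u\|_{\Z_T}\le C\|u\|_{\X_T},\qquad\|u\|_{\Z_T}\le\sup|u(\cdot,0)|+C\ell_T\|u\|_{\X_T}.\label{2.6}
\end{gather}
\end{lemma}

\begin{proof}
Put $A=[u]_Tt^{-\alpha/m}$. Where $\rho\le Ct^{1/m}$ and at times in $[t/2,t]$, we have $|D^2u|\le CA\rho^{\alpha-1}$ and $|u_t|\le CA\rho^{1+\alpha-m}$. Integrate the first bound along a path from $x$ to $x'$ that first moves inwards by $|x-x'|$. This gives \eqref{2.3} for $t'=t$.

Now let $d=|t-t'|^{1/m}$ and $w=u(\cdot,t)-u(\cdot,t')$. Within distance $Cd$ of $x$ there is a ball of radius $cd$ on which $\rho\ge cd$. On this ball $|w|\le CAd^{1+\alpha}$, because $1+\alpha<m$, and $|D^2w|\le CAd^{\alpha-1}$. Hence $|\nabla w|\le CAd^\alpha$ there. The spatial estimate carries both bounds to $x$, which proves \eqref{2.3} and \eqref{2.4}.

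Outside the layer $|u_t|\le[u]_T\ell/t$. Thus $|u(x,t)-u(x,t/2)|\le C[u]_T\ell(x,t)$ everywhere, and summation over the times $2^{-k}t$ gives \eqref{2.5}. Finally, \eqref{2.6} follows from \eqref{2.3}--\eqref{2.5}.
\end{proof}

\begin{lemma}\label{Lsm}
Suppose that $u(x,t)=v(x,s+t)$ with $v\in\X_{T_1}$ and $0<s<T_1$, or that
\begin{equation}\label{2.7}
|\partial_t^jD^ku|\le C_{jk}\,\rho^{1+\alpha-k-mj}\quad\text{whenever }k\ge2\text{ or }j\ge1 .
\end{equation}
Then $[u]_T$ is finite and tends to $0$ as $T\to0$.
\end{lemma}

\begin{proof}
In both cases $|D^ku|_P\le C_u\rho^{1+\alpha-k}$ for $2\le k\le4$, and $|u_t|_P\le C_u\rho^{1+\alpha-m}$. Hence $[u]_T\le C_u\sup\rho^{\alpha-1}r/\omega$. The function under the supremum equals $t^{\alpha/m}$ in the layer. Outside the layer it equals $\rho^\alpha(t\rho^{-m})^{1/4}\le\rho^{\alpha-m\theta}t^\theta$, where $\theta=\min(1/4,\alpha/m)$.
\end{proof}

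We shall use the interior Schauder estimate \cite{So}. For a uniformly parabolic linear equation of fourth order with coefficients in $C^{\gamma,\gamma/4}$, it bounds the $C^{4+\gamma,1+\gamma/4}$ norm of a solution in a smaller cylinder by the supremum of the solution and the $C^{\gamma,\gamma/4}$ norm of the right-hand side. Suppose that $u_t+\nabla\cdot(M(\rho)\nabla\Delta u-F)=0$ in $G\times(0,T]$. The same equation holds for $u-a$ if $a=a(x)$ is affine. Applying the estimate on the rescaled cylinders $W'(P)$, we get
\begin{equation}\label{2.8}
[u]_T\le C\sup_P\frac1{\omega r}\inf_{a\ \rm affine}\ \sup_{W'(P)}|u-a|+C\|F\|_{\Y_T}.
\end{equation}

\begin{lemma}\label{Lint}
Let $n>0$, with $\beta=0$ if $n\geq3$. Let $h$ have all the properties of a solution except possibly \eqref{1.3}, with $0<\alpha\le1$ in \eqref{1.4}. Then $h$ is smooth in $Q$. For $t\ge s>0$ and $\delta=h^{\max(1,n/4)}$,
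\[
|\partial_t^jD^kh|\le C\,h^{\alpha-1}\delta^{2-k}(h^n\delta^{-4})^j\quad\text{whenever }k\ge2\text{ or }j\ge1,
\]
where $C$ depends on $h,s,j,k$. For $n\le4$ the right-hand side is $Ch^{1+\alpha-k-mj}$.
\end{lemma}

\begin{proof}
Smoothness follows from the Schauder estimate by bootstrapping. It therefore suffices to consider a point $(y_0,t_0)$ where $d=h(y_0,t_0)$ is small. Let $\delta=d^{\max(1,n/4)}$ and, for a small $c$, let
\[
W=B_{2c\delta}(y_0)\times[t_0-c^4\delta^4d^{-n},t_0].
\]
Let $\varphi$ be an even mollifier at a scale $\epsilon\le c\delta$, centred in $B_{c\delta}(y_0)$. As long as $d/2\le h\le2d$ on its support,
\[
\Big|\frac{d}{dt}\int h\varphi\Big|=\Big|\int\Delta h\ \nabla\cdot(M(h)\nabla\varphi)\Big|\le Cd^{\,n+\alpha-1}\epsilon^{-2}.
\]
Take first $\epsilon=c\delta$. Then $\int h\varphi$ changes by at most $Cc^2d$ over the time interval, and it differs from $h$ by at most $Ccd$ on $B_{2c\delta}(y_0)$. By continuity, $d/2\le h\le2d$ on $W$.

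Let $a$ be the affine Taylor polynomial of $h(\cdot,t_0)$ at $y_0$, and let $w=(h-a)/(d^{\alpha-1}\delta^2)$. Use the variables $y/\delta$ and $td^n/\delta^4$. Then $|D^2w|\le C$, and the last display gives $|w(t)-w(t')|\le C(\epsilon^2+|t-t'|\epsilon^{-2})$ for all small $\epsilon$. So $w$ and $\nabla w$ are bounded in a parabolic H\"older norm.

The function $w$ solves $w_t+\nabla\cdot(d^{-n}M(h)\nabla\Delta w)=0$, where $h/d=a/d+d^{\alpha-2}\delta^2w$ and $d^{\alpha-2}\delta^2\le1$. The Schauder estimate and bootstrapping bound all derivatives of $w$, as claimed.
\end{proof}

\section{Passage to a fixed domain.}\label{s3}

We use a graph version of the Hanzawa and von Mises transformations, normalised to preserve volume. Let $\chi=\chi_0(\Lambda\rho)$, where $\chi_0\in C_c^\infty(-1,1)$ equals $1$ on $[-1/2,1/2]$. Put
\[
\xi=-\chi\frac{\nabla\rho}{|\nabla\rho|^2},\qquad\zeta=1-\chi,\qquad\text{so that}\quad\zeta-\xi\cdot\nabla\rho=1 .
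\]
The Jacobian of the map $(x,\sigma)\mapsto(x+\sigma\xi,\rho+\sigma\zeta)$ is a polynomial in $\sigma$ that equals $1$ at $\sigma=0$. Replace $\sigma$ by the integral $s$ of this Jacobian from $0$ to $\sigma$. We obtain coordinates
\[
(x,s)\mapsto(Y(x,s),H(x,s)),\qquad|s|<s_0(\Lambda),
\]
in a neighbourhood of the graph of $\rho$, with Jacobian $1$. The functions $Y-x$ and $H-\rho$ are holomorphic in $s$ and have bounded $x$-derivatives up to order six. For fixed $x$, the point $Y(x,s)$ moves along a line with direction $\xi(x)$. Where $|\rho|\le1/(2\Lambda)$ we have $H=\rho$.

For $u$ small in $W^{1,\infty}(G)$, put $\mathsf Y=Y(x,u(x))$ and $\mathsf H=H(x,u(x))$. We say that $u$ \emph{represents} $h$ if
\begin{equation}\label{3.1}
h(\mathsf Y(x))=\mathsf H(x)\ \text{ for }x\in G,\qquad h=0\ \text{ outside }\mathsf Y(G).
\end{equation}
The map $\mathsf Y$ is a small Lipschitz perturbation of the identity, and $\mathsf H$ is comparable to $\rho$. If $u\in C^1(\overline G)$, extend it to $\R^N$ by a higher order reflection and a cutoff. Then \eqref{3.1} on $\R^N$ defines an extension $\tilde h\in\mathcal E$ that depends continuously on $u$ in $C^1$.

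Conversely, suppose that $\|\tilde h-\rho\|_{C^1}$ is small. The implicit function theorem, applied to $\tilde h(Y(x,s))=H(x,s)$, gives a representing function with $\|u\|_{C^1}\le C\|\tilde h-\rho\|_{C^1}$. In the same way, if one member of a continuous family of droplets is represented by a small $u$, then so are the neighbouring members, and $u$ varies continuously in $C^1(\overline G)$.

Now let $u$ depend on $t$, and put $K=D_x\mathsf Y$. Differentiating \eqref{3.1} and using that the Jacobian of $(Y,H)$ is $1$, we find
\begin{equation}\label{3.2}
\nabla h(\mathsf Y)=K^{-T}\nabla\mathsf H=:q(x,u,\nabla u),\qquad h_t(\mathsf Y)\det K=u_t .
\end{equation}
The second formula holds for the derivative with respect to any parameter. From $\zeta-\xi\cdot\nabla\rho=1$ we get
\begin{equation}\label{3.3}
q(x,0,\eta)=\nabla\rho+\eta+O(|\eta|^2).
\end{equation}

We say that $u_t+\nabla\cdot\J=0$ holds \emph{with zero flux} if
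\begin{equation}\label{3.4}
\int_0^T\!\!\int_G(u\phi_t+\J\cdot\nabla\phi)\,dx\,dt=0,\qquad\phi\in C_c^\infty(\overline G\times(0,T)).
\end{equation}
For the fields $M(\rho)\nabla\Delta u$ and $F$, with $u\in\X_T$ and $F\in\Y_T$, this makes sense: for $t\geq s>0$ they are $O(\rho^{n+\alpha-2})$, hence integrable.

\begin{lemma}\label{Leq}
Let $u\in C((0,T];C^1(\overline G))$ be small and represent $h$, and let $u_t$ and $D^2u$ be continuous in the interior. Let $J$ be a vector field such that $J$ and $D_yJ$ are continuous in $Q$ and $J$ is integrable for $t\ge s$, for each $s>0$. Put $\J=\det K\,K^{-1}J(\mathsf Y)$. Then \eqref{3.4} holds if and only if $\iint_Q(h\varphi_t+J\cdot\nabla\varphi)=0$ for all $\varphi\in C_c^\infty(\R^N\times(0,T))$.
\end{lemma}

\begin{proof}
Each identity implies the corresponding pointwise equation. The two pointwise equations are equivalent by \eqref{3.2} and Piola's identity.

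Let $\Phi(y,\eta,t)$ be smooth and compactly supported in $0<t<T$, and put $\phi(x,s,t)=\Phi(Y,H,t)$. Let $\chi_\epsilon=\chi_1(h/\epsilon)$, where $\chi_1$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. Multiply the equation by $\Phi(y,h,t)\chi_\epsilon$, integrate by parts in each of the two sets of variables, and let $\epsilon\to0$. This gives
\begin{multline*}
\iint_Q\Big(\int_0^h\Phi_t\,d\eta+J\cdot\nabla[\Phi(y,h,t)]\Big)=-\lim_{\epsilon\to0}\iint_Q\Phi\,J\cdot\nabla\chi_\epsilon\\
=\int_0^T\!\!\int_G\Big(\int_0^u\phi_t\,ds+\J\cdot\nabla[\phi(x,u,t)]\Big).
\end{multline*}
Since $J$ is integrable, the middle term depends only on $\Phi(y,0,t)$. So the identity for $h$ makes all three terms vanish for every $\Phi$. Choosing $\phi$ independent of $s$ for $|s|\le s_0/2$, we obtain \eqref{3.4}.

Conversely, assume \eqref{3.4}. Mollify it in $t$, and test the equation for the mollified function $u^\delta$ with $\phi(x,u^\delta,t)$. As $\delta\to0$ we have $\J^\delta\to\J$ in $L^1$ and $\nabla u^\delta\to\nabla u$ uniformly. Hence the last term above vanishes for every $\phi$. The choice $\Phi=\varphi(y,t)$ gives the identity for $h$.
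\end{proof}

\section{A linearisation of the transformed problem.}\label{s4}

For later use we include parameters $(\lambda,\tau)\in\R\times\R^N$ near $(1,0)$. If $h$ is a solution, then $h(y-t\tau,\lambda t)$ solves the problem with flux
\[
J=\lambda M(h)\nabla\Delta h+\tau h
\]
and contact angle $g(y-t\tau,\lambda t)$. Let $\J(u)$ be the corresponding field from Lemma \ref{Leq}, and put
\[
\F(u)=M(\rho)\nabla\Delta u-\J(u),\qquad\B(u)=\partial_\nu u-|q(x,u,\nabla u)|+g(\mathsf Y-t\tau,\lambda t).
\]
The problem becomes
\begin{equation}\label{4.1}
\begin{gathered}
u_t+\nabla\cdot\big(M(\rho)\nabla\Delta u-\F(u)\big)=0\quad\text{with zero flux},\\
\partial_\nu u=\B(u)\ \text{ on }\Sigma,\qquad u(\cdot,0)=u_0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{Lnl}
There is $\varepsilon_1>0$ such that the following holds on the ball $\|u\|_{\X_T}\le\varepsilon_1$. The map $(u,\lambda,\tau)\mapsto\F(u)\in\Y_T$ is analytic. The map $(u,\lambda,\tau)\mapsto\B(u)\in\Z_T$ is of class $C^k$ if $g\in C^{k+1}$, and analytic if $g$ is analytic. Moreover,
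\begin{gather*}
\|\F(0)\|+\|\B(0)\|\le\sup_\Sigma\big|g(\cdot,0)-|\nabla\rho|\big|+C\ell_T+\varpi,\\
\|\F'(u)w\|+\|\B'(u)w\|\le\big(C\|u\|+C\ell_T+\varpi\big)\|w\|+C\sup|w(\cdot,0)| .
\end{gather*}
Here $\varpi=C_\rho(|\lambda-1|+|\tau|)$, and $C_\rho$ depends on $\rho$ but not on $T$. If $\bar u\in C^\infty(\overline G)$ is small in $C^1$ and independent of $t$, then $\|\J(\bar u)\|_{\Y_T}\to0$ as $T\to0$.
\end{lemma}

\begin{proof}
Let first $(\lambda,\tau)=(1,0)$. By \eqref{3.2} and the chain rule,
\[
\J(u)=M(\rho)\big(A_0D^3u+A_1(D^2u,D^2u)+A_2D^2u+A_3\big).
\]
The tensors $A_i=A_i(x,u,\nabla u)$ are holomorphic in $(u,\nabla u)$ near $0$, and they are bounded together with two $x$-derivatives. By \eqref{3.3}, $A_0(x,0,0)D^3u=\nabla\Delta u$.

The norm $\langle\cdot\rangle_P$ is submultiplicative up to a constant. Also $\langle M(\rho)\rangle_P\le C\rho^n$, $\omega\le1$, $r\le\ell_T$ and $r^2/\omega\le\ell_T^2$. By \eqref{2.2}, $\F$ is therefore bounded and holomorphic on a complex ball of $\X_T$ of fixed radius. The expressions $\F(0)$ and $\F'(0)w$ contain no third derivatives and no quadratic terms, so $\|\F(0)\|+\|\F'(0)\|\le C\ell_T$. Cauchy's estimate gives $\|\F'(u)-\F'(0)\|\le C\|u\|$. The same bounds give $\|\J(\bar u)\|\to0$.

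The parameter $\lambda$ only multiplies $\J$. The parameter $\tau$ adds the term $\mathsf H\det K\,K^{-1}\tau$, whose norm in $\Y_T$ is at most $C|\tau|\sup\rho^{1-n}r^2/\omega$. The function under the supremum equals $\rho^{3-n-\alpha}t^{\alpha/m}$ in the layer. Outside the layer it equals $\rho^{1-n/2}t^{1/2}$, which is at most $t^{(3-n)/m}$ if $n\geq2$. So this supremum is finite and tends to $0$ with $T$.

By \eqref{2.6}, $u\mapsto\partial_\nu u-(q\cdot q)^{1/2}$ is bounded and holomorphic with values in $\Z_T$. By \eqref{3.3}, its derivative at $0$ is multiplication by a function with bounded $C^1$ norm. Superposition with $g\in C^{k+1}$ is a $C^k$ map on the H\"older algebra $\Z_T$, and it is analytic if $g$ is. The $u$-derivative of the last term of $\B$ is multiplication by $\nabla g\cdot Y_s$, which is bounded in $\Z_T$. The second inequality in \eqref{2.6} and Cauchy's estimate now give the bound for $\B'$. The bound for $\B(0)$ is immediate.
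\end{proof}

\section{A Liouville theorem for the model problem in the half-space.}\label{s5}

Write $x=(x',z)$ with $z>0$, and let $\nabla'$ and $\Delta'$ act in $x'$.

\begin{theorem}\label{TL}
Let $v$ be continuous on $\{z\ge0,\ t\le0\}$ and smooth for $z>0$, $t<0$. Suppose that
\[
\iint(v\phi_t+z^n\nabla\Delta v\cdot\nabla\phi)=0\quad\text{for all }\phi\in C_c^\infty(\{z\ge0,\ t<0\}),
\]
and that $v_z(\cdot,z,\cdot)\to0$ in $L^1_{\rm loc}$ as $z\to0$. Suppose also that, for some $A$ and all $R\ge1$ and $0<z<R$,
\begin{equation}\label{5.1}
\int_{-R^m}^0\int_{|x'|<R}\big(|v|+|\nabla v|+z^{1-\alpha}|D^2v|+z^{2-\alpha}|D^3v|\big)\,dx'\,dt\le AR^A .
\end{equation}

(i) If $v=0$ for all $t$ below some value, then $v\equiv0$.

(ii) If $|v|\le A(1+|x|+|t|^{1/m})^{1+\alpha}$ and $|D^2v|\le Az^{\alpha-1}$, then $v$ is an affine function of $x$ alone.
\end{theorem}

\begin{proof}
Let $w$ be a mollification of $v$ in $(x',t)$ that uses only earlier times. It suffices to prove the assertions for $w$. The function $w$ and all its $(x',t)$-derivatives solve the same problem. They satisfy $w_z\to0$ as $z\to0$, and
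\[
|w|+|\nabla w|+z^{1-\alpha}|D^2w|+z^{2-\alpha}|D^3w|\le C(1+|x|+|t|)^C .
\]
Put $p=\Delta w$. Test functions that are independent of $z$ near $z=0$ give
\begin{equation}\label{5.2}
z^np_z(x',z,t)=-\int_0^z\big(w_t+s^n\Delta'p\big)(x',s,t)\,ds .
\end{equation}
Since $n+\alpha>1$, it follows that $z^np_z=O(z)$.

Let $\Pi_R=\{|x|<R,\ z>0,\ -R^m<t<0\}$ and
\begin{gather*}
E_w(R)=\int_{\Pi_R}|\nabla w|^2,\\
I_w(R)=E_w(R)+R^{m-2}\int_{\Pi_R}z^n|D^2w|^2+R^m\int_{\Pi_R}z^n|\nabla p|^2 .
\end{gather*}
The integrands are $O(1+z^{n+2\alpha-2}+z^{2-n})$ near $z=0$. As $n<3$, both quantities are finite and grow at most polynomially. The same is true for every $\partial_t^kw$. We claim that, with $\theta=\min(n,2)/8$,
\begin{gather}
I_w(R)\le CE_w(4R)^\theta I_w(4R)^{1-\theta},\label{5.3}\\
R^{2m}E_{w_t}(R)\le CI_w(2R)^{1/2}\big(R^{2m}I_{w_t}(2R)\big)^{1/2}.\label{5.4}
\end{gather}
By scaling we may take $R=1$.

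For a cutoff $\eta$ and $\phi=\eta z^2$, integration by parts gives
\[
\int\phi|D^2w|^2=-\int\phi\,\nabla w\cdot\nabla p+\frac12\int|\nabla w|^2\Delta\phi .
\]
Hence $\int_{\Pi_2}z^2|D^2w|^2\le CE_w(4)^{1/2}I_w(4)^{1/2}$. If $n<2$, then $p$ is locally bounded, by \eqref{5.2}. The $H^2$ estimate for the even reflection of $w$ and Hardy's inequality $\int(\eta p)^2\le4\int z^2|\partial_z(\eta p)|^2$ then give $\int_{\Pi_2}|D^2w|^2\le CI_w(4)$. Using H\"older's inequality when $n<2$, and $z^n\le Cz^2$ when $n\geq2$, we obtain
\begin{equation}\label{5.5}
\int_{\Pi_2}z^n|D^2w|^2\le CE_w(4)^{2\theta}I_w(4)^{1-2\theta}.
\end{equation}

Next let $\tilde w$ be $w$ or $w_t$. Let $\eta\ge0$ be a cutoff that equals $1$ on $\Pi_1$ and vanishes near $|x|=2$ and near $t=-2^m$. Multiplying the equation by $\nabla\cdot(\eta\nabla\tilde w)$, we get
\[
\int_{\Pi_2}\eta\,\nabla w_t\cdot\nabla\tilde w=-\int_{\Pi_2}z^n\nabla p\cdot\nabla\big(\nabla\cdot(\eta\nabla\tilde w)\big).
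\]
There are no boundary terms, because $\tilde w_z\to0$ and $z^np_z\,D^2\tilde w=O(z^\alpha)$. Note that $\nabla(\nabla\cdot(\eta\nabla\tilde w))=\eta\nabla\Delta\tilde w+O(|D^2\tilde w|+|\nabla\tilde w|)$. For $\tilde w=w_t$ the identity gives \eqref{5.4}. For $\tilde w=w$ it gives
\[
\int_{\Pi_1}z^n|\nabla p|^2\le CE_w(2)+CI_w(2)^{1/2}\Big(E_w(2)+\int_{\Pi_2}z^n|D^2w|^2\Big)^{1/2}.
\]
Together with \eqref{5.5} this proves \eqref{5.3}.

Put $e(f)=\limsup_{R\to\infty}\ln f(R)/\ln R$. If $\nabla w\not\equiv0$, then $0\le e(E_w)\le e(I_w)<\infty$, and \eqref{5.3} shows that $e(I_w)=e(E_w)$. The same applies to $w_t$. So if $\nabla w_t\not\equiv0$, then \eqref{5.4} yields
\[
0\le e(E_{w_t})\le e(E_w)-2m .
\]
This step can be repeated only finitely often. Hence $\nabla\partial_t^kw\equiv0$ for some $k$, and the equation gives $\partial_t^{k+1}w\equiv0$. Thus $w$ is a polynomial in $t$, which proves (i).

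In case (ii), $w$ grows sublinearly in $t$, since $1+\alpha<m$. So $w_t=0$ and $\Delta p+np_z/z=0$. Uniformly in $x'$ we have $|p|+|\Delta'p|\le Cz^{\alpha-1}$, and then $|p_z|\le Cz^\alpha$ by \eqref{5.2}. Hence $p$ is bounded, $p_z=0$ at $z=0$, and $p\to0$ uniformly as $z\to\infty$.

The function $b=|x'|^2-Nz^2-z$ satisfies $\Delta b+nb_z/z<0$ and $b_z=-1$ at $z=0$. Therefore $\pm p-\epsilon b$ attains its maximum over $\{0\le z\le Z\}$ on $z=Z$. Letting $\epsilon\to0$ and then $Z\to\infty$, we find $p=0$. The even reflection of $w$ is thus harmonic and of subquadratic growth, so it is affine.
\end{proof}

\section{The linear problem in a smooth domain.}\label{s6}

Consider the problem
\begin{equation}\label{6.1}
\begin{gathered}
u_t+\nabla\cdot\big(M(\rho)\nabla\Delta u-F\big)=0\quad\text{with zero flux},\\
\partial_\nu u=\psi\ \text{ on }\Sigma,\qquad u(\cdot,0)=u_0 .
\end{gathered}
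\end{equation}

\subsection{The Schauder estimate.}

\begin{proposition}\label{Pest}
There are $\ell_0$ and $C_0$, depending only on $N,n,\alpha,\Lambda$, such that for $\ell_T\le\ell_0$ every solution $u\in\X_T$ of \eqref{6.1} satisfies
\begin{equation}\label{6.2}
\|u\|_{\X_T}\le C_0\big(\|F\|_{\Y_T}+\|\psi\|_{\Z_T}+\|u_0\|_{W^{1,\infty}}\big).
\end{equation}
\end{proposition}

\begin{proof}
Suppose not. Then there are $\beta_j$, $\Lambda$-regular functions $\rho_j$, times $T_j$ with $\ell_{T_j}\to0$, and solutions $u_j$ of norm $1$ whose data tend to $0$ in norm. By \eqref{2.5}, $\sup|u_j|\to0$. By \eqref{2.8}, there are $c>0$ and points $P_j=(x_j,t_j)$ such that, along a subsequence, one of the following holds:
\[
{\rm(A)}\ \ |\nabla u_j(P_j)|\ge c,\qquad\qquad{\rm(B)}\ \ \inf_{a\ \rm affine}\ \sup_{W'(P_j)}|u_j-a|\ge c\,\omega_jr_j .
\]
Here $\omega_j=\omega(P_j)$ and $r_j=r(P_j)$. Put $\vartheta_j=\rho_j(x_j)t_j^{-1/m}$. We pass to subsequences freely. In each case below, the bound $[u_j]\le1$ gives local convergence in the interior of the rescaled functions, of their $x$-derivatives up to order four, and of their $t$-derivatives. The rescaled $F_j$ tend to $0$.

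\emph{Case 1: $\vartheta_j\to\infty$.} Put
\[
v_j(x,t)=r_j^{-1}\big(u_j(x_j+r_jx,t_jt)-u_j(x_j,0)\big).
\]
Since $r_j/\rho_j(x_j)=\vartheta_j^{-m/4}\to0$, the rescaled domains exhaust $\R^N$. The rescaled coefficient $M(\rho_j)/\rho_j(x_j)^n$ tends to a constant $c_0\geq1$. The limit $v$ solves $v_t+c_0\Delta^2v=0$ in $\R^N\times(0,1]$, and $|v|\le Ct^{1/4}$ by \eqref{2.5}. By the Fourier transform, $v=0$. This contradicts both (A) and (B).

In the remaining cases $\vartheta_j$ is bounded. Let $\bar x_j$ be the boundary point nearest to $x_j$, and rotate so that the inner normal there is $e_N$. If $d_j\to0$, then $\rho_j(\bar x_j+d_jx)/d_j\to\gamma z$ with $\gamma\in[\Lambda^{-1},\Lambda]$. The rescaled domains converge to the half-space, and $d_j^{-n}M(\rho_j)\to\gamma^nz^n$. The factor $\gamma^n$ is removed by a change of the time unit.

\emph{Case 2: either (A) holds, or (B) holds and $\vartheta_j$ is bounded away from $0$.} With $d_j=t_j^{1/m}$ put
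\[
v_j(x,t)=d_j^{-1}\big(u_j(\bar x_j+d_jx,t_jt)-u_j(\bar x_j,0)\big).
\]
By Lemma \ref{Ltr}, $v_j$ and $\nabla v_j$ converge locally uniformly up to the boundary for $0<t\le1$. The limit satisfies $v_z=0$ on $z=0$, $|\nabla v|\le1$, and
\begin{gather*}
|v|\le C\max\big(t^{1/m},(tz^n)^{1/4}\big),\\
|D^kv|\le Cz^{1+\alpha-k}\,t^{-\alpha/m}(1+z^m/t)^{1/2},\qquad k=2,3 .
\end{gather*}
Locally in $t>0$, the rescaled fluxes are bounded by a constant times the power $n+\alpha-2>-1$ of the distance to the boundary. So they are uniformly integrable, and the zero flux identity passes to the limit.

Since $\alpha/m<1/2$, the bound for $D^kv$ is integrable at $t=0$. Hence $v$, extended by zero to $t<0$, still satisfies the identity, and it satisfies \eqref{5.1}. It is smooth for $z>0$ by interior regularity. Theorem \ref{TL}(i), after a shift in time, gives $v=0$. This is again a contradiction.

\emph{Case 3: (B) holds and $\vartheta_j\to0$.} Now $r_j=\rho_j(x_j)$ and $\omega_j=r_j^\alpha t_j^{-\alpha/m}$. Let $a_j$ be the affine Taylor polynomial of $u_j(\cdot,t_j)$ at $\bar x_j$, and put
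\[
v_j(x,t)=(\omega_jr_j)^{-1}(u_j-a_j)(\bar x_j+r_jx,\ t_j+r_j^mt).
\]
As $r_j^m/t_j\to0$, the limit $v$ is defined for all $t\le0$. By Lemma \ref{Ltr}, $v_j$ and $\nabla v_j$ converge up to the boundary, and
\begin{gather*}
|v|\le C(|x|+|t|^{1/m})^{1+\alpha},\qquad|\nabla v|\le C(|x|+|t|^{1/m})^\alpha,\\
|D^kv|\le Cz^{1+\alpha-k},\qquad k=2,3 .
\end{gather*}
We have $\nabla a_j\cdot\nu(\bar x_j)=\psi_j(\bar x_j,t_j)$, and the curvature of the boundary is bounded. So on bounded parts of the rescaled boundary
\[
|\partial_\nu v_j|\le C\big(\|\psi_j\|_{\Z_{T_j}}+r_j/\omega_j\big),\qquad r_j/\omega_j=r_j^{1-\alpha}t_j^{\alpha/m}\to0 .
\]
The zero flux identity passes to the limit as in Case 2. By Theorem \ref{TL}(ii), $v$ is affine, which contradicts (B).
\end{proof}

\subsection{Solvability.}

In this subsection constants may depend on $\rho$. We treat each component of $G$ separately, so we may assume that $G$ is connected.

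\begin{lemma}\label{Lell}
There is a bounded linear operator $\mathcal R$ from the functions of mean zero in $L^\infty(G)$ to the functions of mean zero in $C^{1+\alpha}(\overline G)$ with the following properties. If $u=\mathcal Rf$ and $p=\Delta u$, then $\partial_\nu u=0$ and
\begin{equation}\label{6.3}
\int_GM(\rho)\nabla p\cdot\nabla\phi=-\int_Gf\phi,\qquad\phi\in C^1(\overline G).
\end{equation}
If $f\in C^1(\overline G)$, possibly complex valued, then $\int_G\nabla\mathcal Rf\cdot\nabla\bar f\ge0$.
\end{lemma}

\begin{proof}
Hardy's inequality in the normal direction and Poincar\'e's inequality in an interior subdomain give, for $p$ of mean zero,
\[
\int_G|p|\le C\int_G\rho|\nabla p|\le C\Big(\int_GM(\rho)|\nabla p|^2\Big)^{1/2}.
\]
The second step uses $\rho^{2-n}\in L^1$, that is, $n<3$. Let $\mathcal V$ be the space of $\phi\in L^1\cap H^1_{\rm loc}$ with $\int M(\rho)|\nabla\phi|^2<\infty$. By the Riesz theorem, there is a unique $p\in\mathcal V$ of mean zero that satisfies \eqref{6.3} for all $\phi\in\mathcal V$.

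Let $f$ be real with $|f|\le1$. The function $b=\int_\rho^{\max\rho}s\,M(s)^{-1}ds$ belongs to $\mathcal V$, and $M(\rho)\nabla b=-\rho\nabla\rho$. Hence
\[
\int_GM(\rho)\nabla b\cdot\nabla\phi=\int_G(|\nabla\rho|^2+\rho\Delta\rho)\phi,\qquad\phi\in\mathcal V .
\]
Here $|\nabla\rho|^2+\rho\Delta\rho\ge c>0$ on some collar $\{\rho\le\delta\}$. Outside the collar $|p|\le C$, by interior estimates. For large $C_1$, the function $\phi=\max(\pm p-C_1(1+b),0)$ is therefore supported in the collar, and the two identities give $\int M(\rho)|\nabla\phi|^2\le0$. Thus $|p|\le C_1(1+b)\le C\rho^{\alpha-1}$, by \eqref{2.1}.

Let $u$ be the solution of mean zero of $\Delta u=p$, $\partial_\nu u=0$. The Neumann function $\mathcal G$ of a smooth bounded domain satisfies $|D_x^k\mathcal G(x,y)|\le C|x-y|^{2-N-k}$ for $k=1,2$; see \cite{SoG}. Also $\int_{G\cap B_s}|p|\le Cs^{N-1+\alpha}$ for every ball $B_s$. Summing over dyadic annuli, we get
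\[
|\nabla u(x)-\nabla u(x')|\le C\!\int_{|x-y|<3d}\!\frac{|p|\,dy}{|x-y|^{N-1}}+C\!\int_{|x'-y|<4d}\!\frac{|p|\,dy}{|x'-y|^{N-1}}+Cd\!\int_{|x-y|>3d}\!\frac{|p|\,dy}{|x-y|^{N}},
\]
where $d=|x-x'|$, and the right-hand side is at most $Cd^\alpha$. Finally, $\int\nabla u\cdot\nabla\bar f=-\int p\bar f=\int M(\rho)|\nabla p|^2$.
\end{proof}

\begin{theorem}\label{Tlin}
Let $\ell_T\le\ell_0$. For all $F\in\Y_T$, $\psi\in\Z_T$ and $u_0\in W^{1,\infty}(G)$, problem \eqref{6.1} has a unique solution $u=\mathcal S(F,\psi,u_0)\in\X_T$, and \eqref{6.2} holds.
\end{theorem}

\begin{proof}
Only existence remains to be shown. By Lemma \ref{Ltr} and dominated convergence, a bounded sequence of solutions in $\X_T$ whose data converge locally uniformly has a subsequence that converges to a solution with the limit data. In view of \eqref{6.2}, we may thus replace the data by approximations with bounded norms.

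First approximate $u_0$ by smooth functions. Subtracting a smooth $u_0$ from $u$ reduces the problem to $u_0=0$. Next multiply $F$ by cutoffs in $\rho/\epsilon$ and $t/\epsilon$, multiply $\psi$ by a cutoff in $t/\epsilon$, and mollify on a much smaller scale. The norms grow by at most a fixed factor. So we may assume that $F$ and $\psi$ are smooth and vanish for $t\le t_0$, with $t_0>0$, and that $F$ vanishes near $\Sigma$.

Let $\Psi(\cdot,t)$ be the function of mean zero with $\nabla\Delta\Psi=0$ and $\partial_\nu\Psi=\psi$. Then $f=\nabla\cdot F-\Psi_t$ is smooth and has mean zero. Continue it smoothly beyond $T$, with compact support in $t$. It suffices to solve
\begin{equation}\label{6.4}
w=\mathcal R(f-w_t)
\end{equation}
and to put $u=w+\Psi$.

The operator $\mathcal R$ is compact on the functions of mean zero in $C^1(\overline G)$. Let ${\rm Re}\,\mu\ge0$. By Lemma \ref{Lell}, the equation $(1+\mu\mathcal R)v=\mathcal Rf_1$ implies $\|\nabla v\|_{L^2}\le\|\nabla\mathcal Rf_1\|_{L^2}$. Hence $1+\mu\mathcal R$ is injective, and so invertible. Combine the inequalities
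\[
\|v\|_{C^1}\le C(\|f_1\|_\infty+|\mu|\,\|v\|_\infty),\qquad\|v\|_\infty\le\epsilon\|v\|_{C^1}+C\epsilon^{-N/2}\|v\|_{L^2}
\]
with Poincar\'e's inequality. This gives $\|v\|_{C^1}\le C(1+|\mu|)^{1+N/2}\|f_1\|_\infty$.

The Laplace transform $\hat f(\mu)$ is $O(e^{-t_0{\rm Re}\,\mu}(1+|\mu|)^{-k})$ for every $k$. Therefore
\[
w(t)=\frac1{2\pi i}\int_{i\R}e^{\mu t}(1+\mu\mathcal R)^{-1}\mathcal R\hat f(\mu)\,d\mu
\]
is smooth in $t$ with values in $C^1(\overline G)$, vanishes for $t\le t_0$, and solves \eqref{6.4}. By Lemma \ref{Lell}, it is smooth in $t$ with values in $C^{1+\alpha}(\overline G)$.

So $u$ solves \eqref{6.1} and is smooth in the interior. For $t\ge t_0$ we have $r\sim\rho$ and $\omega\sim\rho^\alpha$, whence
\[
\inf_a\sup_{W'(P)}|u-a|\le C(\rho^{1+\alpha}+\rho^m)\le C\omega r .
\]
By \eqref{2.8}, $u\in\X_T$.
\end{proof}

\section{The proof of Theorem \ref{T1}.}\label{s7}

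\begin{proposition}\label{Pfix}
There are $0<\varepsilon_0<\varepsilon$ and $\ell_1>0$, depending only on $N,n,\alpha,\Lambda$, with the following property. Suppose that
\begin{equation}\label{7.1}
\ell_T\le\ell_1,\qquad\|u_0\|_{W^{1,\infty}}\le\varepsilon_0,\qquad\sup_\Sigma\big|g(\cdot,0)-|\nabla\rho|\big|\le\varepsilon_0,
\end{equation}
and that $(\lambda,\tau)$ is close to $(1,0)$. Then \eqref{4.1} has exactly one solution with $\|u\|_{\X_T}\le\varepsilon$. It is Lipschitz in $u_0$, with a constant independent of $T$. It depends on $(u_0,\lambda,\tau)$ in a $C^k$ way if $g\in C^{k+1}$, and analytically if $g$ is analytic. If $u_0\in C^1(\overline G)$ represents a droplet with $|\nabla h_0|=g(\cdot,0)$ on $\Gamma_0$, then $u\in C([0,T];C^1(\overline G))$.
\end{proposition}

\begin{proof}
Consider the map $u\mapsto\mathcal S(\F(u),\B(u),u_0)$ on the closed convex set
\[
\{\|u\|_{\X_T}\le\varepsilon,\ u(\cdot,0)=u_0\},
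\]
which contains $\mathcal S(0,0,u_0)$ if $C_0\varepsilon_0\le\varepsilon$. By Lemma \ref{Lnl} and \eqref{6.2}, the map has Lipschitz constant at most $C(\varepsilon+\ell_1+\varpi)$, and its values have norm at most $C(\varepsilon^2+\varepsilon_0+\ell_1+\varpi)$. Choose first $\varepsilon$, and then $\varepsilon_0,\ell_1,\varpi$, so small that these numbers are at most $1/2$ and $\varepsilon/2$. We obtain a unique fixed point, and the same estimates give its Lipschitz dependence on $u_0$.

The derivative of the map sends $\X_T$ into the subspace of functions that vanish at $t=0$, and on this subspace its norm is at most $1/2$. So the identity minus this derivative is invertible on $\X_T$. The implicit function theorem gives the stated dependence on $(u_0,\lambda,\tau)$.

Continuity in $C^1$ for $t>0$ follows from Lemma \ref{Ltr}. To treat $t=0$, take $\bar u\in C^\infty(\overline G)$ with $\|\bar u-u_0\|_{C^1}\le\eta$. For small $\eta$ and $T$ we have $\|\bar u\|_{\X_T}<\varepsilon$, and
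\[
u-\bar u=\mathcal S\big(\F(u)-\F(\bar u)-\J(\bar u),\ \B(u)-\partial_\nu\bar u,\ u_0-\bar u\big).
\]
Absorbing the differences $\F(u)-\F(\bar u)$ and $\B(u)-\B(\bar u)$ by Lemma \ref{Lnl}, we get
\[
\|u-\bar u\|_{\X_T}\le C\big(\eta+\|\J(\bar u)\|_{\Y_T}+\|\B(\bar u)-\partial_\nu\bar u\|_{\Z_T}\big).
\]
As $T\to0$, the second term tends to $0$. The upper limit of the third term is at most $C\eta$, by the condition on $|\nabla h_0|$. Hence $\limsup_{t\to0}\|u(\cdot,t)-u_0\|_{C^1}\le C\eta$, and $\eta$ is arbitrary.
\end{proof}

Apart from its last assertion, Proposition \ref{Pfix} also covers Lipschitz data with small corners and a small error in the initial contact angle.

\medskip
\emph{Step 1: existence.} Apply the scaling \eqref{1.6} to an extension $\tilde h_0$. Let $\rho$ be the convolution of the rescaled function $\tilde h_0^\delta$ with a fixed even mollifier. For small $\delta$, the function $\rho$ is $\Lambda$-regular with $\Lambda$ independent of $\delta$. Indeed, $\nabla\tilde h_0^\delta$ is bounded, it is bounded away from $0$ on $\{|\tilde h_0^\delta|\le2\}$, and $\delta^{3-n}\beta(1+\max\rho)^{3-n}$ is bounded.

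Since $\nabla\tilde h_0$ is uniformly continuous, $\|\rho-\tilde h_0^\delta\|_{C^1}\to0$ as $\delta\to0$. The last quantity in \eqref{7.1}, formed with the rescaled $g$, also tends to $0$. Fix $\delta$ so that the last two conditions in \eqref{7.1} hold with $\varepsilon_0/2$, and then fix $T$ with $\ell_T\le\ell_1$.

Proposition \ref{Pfix} with $(\lambda,\tau)=(1,0)$ and Lemma \ref{Leq} give a solution $h$. It satisfies \eqref{1.4} because $|D^2h(\mathsf Y)|\le C(1+|D^2u|)$. The same $\delta$, $\rho$ and $T$ serve for all initial times near $0$ and all compatible droplets with an extension near $\tilde h_0$. For an initial time $s$ we use the spaces defined with $t-s$ in place of $t$.

\medskip
\emph{Step 2: uniqueness.} Let $h_1$ and $h_2$ be solutions with the same data. Decreasing their exponents in \eqref{1.4}, we may assume that both equal an $\alpha$ that satisfies \eqref{2.1}. Take the last time up to which $h_1=h_2$ as the new initial time. It suffices to prove equality for a short time after it.

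Choose $\delta$ and $\rho$ as in Step 1. On a short interval $[0,T']$, the solutions are represented by $u_i\in C([0,T'];C^1(\overline G))$, and \eqref{7.1} holds for every initial time $s$ in this interval, with datum $u_i(\cdot,s)$. By Lemma \ref{Lint} and implicit differentiation of \eqref{3.1}, $u_i$ satisfies \eqref{2.7} for $t\ge s>0$. By Lemma \ref{Leq}, it solves \eqref{4.1}.

Fix $s>0$, and let $u$ be the solution from Proposition \ref{Pfix} with initial time $s$ and datum $u_i(\cdot,s)$. We claim that $u=u_i$ on $[s,T']$. Suppose that they agree up to a time $s'\in[s,T')$. On a sufficiently short interval that starts at $s'$, both have norm at most $\varepsilon$. This follows from Lemma \ref{Lsm} and continuity in $C^1$, or, for $u$ when $s'=s$, from its construction. By Proposition \ref{Pfix} they agree on this interval, and the claim follows.

The Lipschitz dependence on the datum now gives
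\[
\|(u_1-u_2)(\cdot,t)\|_{C^1}\le C\|(u_1-u_2)(\cdot,s)\|_{C^1},\qquad 0<s<t\le T'.
\]
Letting $s\to0$, we obtain $u_1=u_2$.

\medskip
\emph{Step 3: the maximal solution.} By Steps 1 and 2, local solutions fit together into a maximal one. Their extensions are patched by a partition of unity in $t$. The existence time in Step 1 is locally uniform. So near any positive time the solution is given by Proposition \ref{Pfix}, started slightly earlier, with any $\alpha$ in \eqref{2.1}. This proves \eqref{1.4} for all these $\alpha$.

Suppose that extensions of $h(\cdot,t_k)$ converge to an element of $\mathcal E$ as $t_k\to T^*<\infty$. The limit is compatible with $g(\cdot,T^*)$. The solution restarted at $t_k$, with $k$ large, then exists beyond $T^*$, which is impossible. This proves (a).

\medskip
\emph{Step 4: smoothness of the free boundary.} By Step 3 we may assume that $h$ is given by Proposition \ref{Pfix}, and consider a time $t_0\in(0,T)$. Let $u^{\lambda,\tau}$ be the solution with parameters $(\lambda,\tau)$. Undoing the translation and the change of time turns it into a solution of the original problem. By uniqueness, $u^{\lambda,\tau}$ represents $h(y-t\tau,\lambda t)$.

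Fix $x_0\in\Sigma$ and take $\tau\perp\xi(x_0)$. The point
\[
\big(Y(x_0,u^{\lambda,\tau}(x_0,t_0))-t_0\tau,\ \lambda t_0\big)
\]
lies on $S$, and its spatial part has the form $x_0-t_0\tau+\sigma(\lambda,\tau)\xi(x_0)$. The direction $\xi(x_0)$ is transversal to $\Gamma_t$. So $S$ is locally the graph of $\sigma$. By Proposition \ref{Pfix}, $\sigma$ is of class $C^k$ if $g\in C^{k+1}$, and analytic if $g$ is analytic.

By \eqref{3.2}, at $(\lambda,\tau)=(1,0)$ we have
\[
\partial_\lambda u^{\lambda,\tau}=t\,u_t,\qquad\nabla_\tau u^{\lambda,\tau}=-t\det K\ \nabla h(\mathsf Y).
\]
Both belong to $\X_T$, already for $g\in C^2$. In particular $h$ is $C^1$ in $(y,t)$ up to $S$. The normal $\nabla h/|\nabla h|$ and the velocity $V=-h_t/|\nabla h|$ are smooth functions of these two expressions. By Lemma \ref{Ltr}, they are locally $C^{1+\alpha}$ in $x$ and $C^{(1+\alpha)/m}$ in $t$ on $\Sigma\times(0,T]$. Since $\mathsf Y$ is a $C^{1+\alpha}$ diffeomorphism, $\Gamma_t$ is of class $C^{2+\alpha}$. This proves (b).

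\medskip
\emph{Step 5: the velocity law.} Let $g\in C^\infty$. For small $z\geq0$, let $x(z)$ be the point on the inner normal at $x_0$ where $\rho=z$. For $\tau\perp\xi(x_0)$ put
\[
\mathsf y(\tau,z,t)=Y\big(x(z),u^{t/t_0,\tau}(x(z),t_0)\big)-t_0\tau .
\]
Then $h(\mathsf y,t)=z$, and $(\tau,z)$ are $C^1$ coordinates up to the free boundary. Let $p=\Delta h(\mathsf y,t)$. The map $(\lambda,\tau)\mapsto u^{\lambda,\tau}\in\X_T$ is smooth. Hence all $(\tau,t)$-derivatives of $\mathsf y$ are $C^1$ up to $z=0$, all $\tau$-derivatives of $p$ are $O(z^{\alpha-1})$, and all $\tau$-derivatives of $p_z$ are $O(z^{\alpha-2})$.

Let $L=D_{\tau,z}\mathsf y$ and $j=|\det L|$. In these coordinates the flux is
\[
(J',J_z)=M(z)\,j\,L^{-1}L^{-T}\nabla_{\tau,z}p,\qquad\text{and}\qquad J_z=jM(h)\nabla\Delta h\cdot\nabla h .
\]
Since $h$ is $C^1$ up to $S$, identity \eqref{1.3} gives, as in \eqref{5.2},
\[
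J_z=-\int_0^z\big(jh_t+\nabla_\tau\cdot J'\big)\,dz .
\]
The function $jh_t=-j\nabla h\cdot\mathsf y_t$ has bounded $\tau$-derivatives, and those of $J'$ are $O(z^{n+\alpha-2})$. So $J_z$ and its $\tau$-derivatives tend to $0$ with $z$.

Eliminating $p_z$, we can write $J'=bJ_z+M(z)B\nabla_\tau p$, where $b$ and $B$ have bounded $\tau$-derivatives. As $n+\alpha>1$, it follows that $\nabla_\tau\cdot J'\to0$. Therefore $J_z/z\to-jh_t$, locally uniformly in $(\tau,t)$. This is \eqref{1.5}, and Theorem \ref{T1} is proved.

\section{The proofs of Theorems \ref{T2} and \ref{T3}.}\label{s8}

\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{1.6} we may take $R=1$. The function $\rho=\tilde h_1$ is $\Lambda$-regular for some $\Lambda$, and $\rho=(1-|x|^2)/2$ in the unit ball $G$. Fix $T$ with $\ell_T\le\ell_1$. By Proposition \ref{Pfix}, the map $\Phi:u_0\mapsto u(\cdot,T)$ is analytic near $0$ in $C^1(\overline G)$. The nearby caps form a smooth manifold of fixed points of $\Phi$. Its tangent space at $0$ is
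\[
E_0={\rm span}\{1+|x|^2,\ x_1,\dots,x_N\}.
\]

\emph{The linearised flow.} By \eqref{3.2}, a variation $v$ of $u$ at $u=0$ is also the variation of $h$. We have $\nabla\Delta\rho=0$ and $D^2\rho=-I$ in $G$, and $\xi=x$ on $\Sigma$. So the linearisation of \eqref{4.1} at $0$ is
\[
v_t+\nabla\cdot(M(\rho)\nabla\Delta v)=0\ \text{ with zero flux},\qquad x\cdot\nabla v=v\ \text{ on }\Sigma .
\]
By the proof of Proposition \ref{Pfix}, this problem is uniquely solvable in $\X_{T'}$ for every $T'\le T$. By Lemma \ref{Lsm}, it defines a semigroup $\mathcal U(t)$ on $C^1(\overline G)$, with $\Phi'(0)=\mathcal U(T)$. This operator is compact, by \eqref{2.3}.

The generalized eigenspace of a nonzero eigenvalue of $\mathcal U(T)$ is finite-dimensional and invariant under $\mathcal U(t)$. On it the semigroup is continuous, by \eqref{2.5}, so $\mathcal U(t)=e^{-tA}$ for a matrix $A$. Let $v$ belong to this space and let $w=Av$. Then $x\cdot\nabla v=v$ on $\Sigma$, $|D^kv|\le C\rho^{1+\alpha-k}$ for $k=2,3$, and
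\[
\int_GM(\rho)\nabla\Delta v\cdot\nabla\phi=-\int_Gw\phi,\qquad\phi\in C^1(\overline G).
\]
In particular $\int_Gw=0$.

Let $v_l$ and $w_l$ be the projections onto the spherical harmonics of degree $l$; for $N=1$ these are the even and odd parts. They have the same properties. For $p=\Delta v_l$, the angular derivatives are $O(\rho^{\alpha-1})$. Radial integration, as in \eqref{5.2}, then gives $M(\rho)\,x\cdot\nabla p=O(\rho)$. We may therefore multiply the equation by $\bar p$ and integrate by parts:
\begin{equation}\label{8.1}
\mathfrak q(w_l,v_l):=\int_G\nabla w_l\cdot\nabla\bar v_l-\int_\Sigma w_l\bar v_l=\int_GM(\rho)|\nabla\Delta v_l|^2 .
\end{equation}
For $l\ge1$ we have $\mathfrak q(v_l,v_l)\ge0$, since the Steklov eigenvalue of degree $l$ in the ball is $l$. The same holds for $l=0$ if $v_0$ has mean zero. Indeed, then $\int_\Sigma v_0=\int_Gx\cdot\nabla v_0$, and the Cauchy--Schwarz inequality gives
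\[
\int_\Sigma|v_0|^2\le\frac1{N+2}\int_G|\nabla v_0|^2 .
\]

Suppose that $Av=\mu v$ with $\mu\ne0$ and $v\neq0$. Then $v$ has mean zero. Choose $l$ with $v_l\ne0$. The right-hand side of \eqref{8.1} is positive, since otherwise $\mu v_l=0$. Hence $\mu>0$.

Suppose that $Av=0$. By \eqref{8.1}, $\Delta v$ is constant. Subtracting a multiple of $1+|x|^2$ leaves a harmonic function with $x\cdot\nabla v=v$ on $\Sigma$, and such a function is linear. So $v\in E_0$.

Finally, suppose that $Av=w$ and $Aw=0$. Then $w\in E_0$ has mean zero, so it is linear. Thus $\mathfrak q(w,v_1)=0$. By \eqref{8.1}, $\nabla\Delta v_1=0$, and so $w=w_1=0$.

We conclude that $C^1(\overline G)=E_0\oplus E_1$, where $\mathcal U(T)$ is the identity on $E_0$ and leaves $E_1$ invariant, with spectral radius less than $1$ there. Choose an equivalent norm in which $\|\mathcal U(T)|_{E_1}\|\le\vartheta<1$.

\emph{The nonlinear flow.} Parametrise the nearby caps as $\mathsf c(a)=a+O(|a|^2)$, $a\in E_0$. Every small $u$ can be written uniquely as $u=\mathsf c(a)+w$ with $w\in E_1$. If $|a|+\|w\|\le\eta$, then
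\[
\Phi(u)=\mathsf c(a)+\mathcal U(T)w+O(\eta\|w\|).
\]
The coordinates $(a',w')$ of $\Phi(u)$ therefore satisfy
\[
|a'-a|\le C\eta\|w\|,\qquad\|w'\|\le(\vartheta+C\eta)\|w\| .
\]
Fix $\eta$ with $\vartheta+C\eta<1$. For sufficiently small $u_0$, all iterates $\Phi^k(u_0)$ remain in the region $|a|+\|w\|\le\eta$, and they converge geometrically to some $\mathsf c(a_\infty)$.

The Lipschitz dependence in Proposition \ref{Pfix} controls the intermediate times. So the solution can be restarted at every time, it is global, and $\|u(\cdot,t)-\mathsf c(a_\infty)\|_{C^1}\le Ce^{-ct}$. The extension of the limit cap constructed in Section \ref{s3} is of class $C^2$. Hence, by \eqref{3.2}, the same decay holds for the extensions. The volume is conserved by \eqref{1.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume that $\alpha\le1$ in \eqref{1.4}. For $n\geq3$, $t\geq s>0$ and $h\le1$, Lemma \ref{Lint} gives
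\[
|h_t|\le Ch^{\,n+\alpha-1-2\max(1,n/4)}\le Ch^\alpha .
\]
Near a point of $S$, choose coordinates in which $\partial_N\tilde h\ge c>0$. The level sets $\{\tilde h=\epsilon\}$ are then graphs $y_N=f_\epsilon(y',t)$, and $|\partial_tf_\epsilon|\le C\epsilon^\alpha$ for $\epsilon>0$. Letting $\epsilon\to0$, we see that $f_0$ does not depend on $t$. Thus $\Gamma_t$ is constant for $t>0$, and by continuity it equals $\Gamma_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{O} Otto, F.: Lubrication approximation with prescribed nonzero contact angle. Comm. Partial Differential Equations \textbf{23}, 2077--2164 (1998).

\bibitem{BGK} Bertsch, M., Giacomelli, L., Karali, G.: Thin-film equations with ``partial wetting'' energy: existence of weak solutions. Phys. D \textbf{209}, 17--27 (2005).

\bibitem{K1} Kn\"upfer, H.: Well-posedness for the Navier slip thin-film equation in the case of partial wetting. Comm. Pure Appl. Math. \textbf{64}, 1263--1296 (2011).

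\bibitem{KM} Kn\"upfer, H., Masmoudi, N.: Darcy's flow with prescribed contact angle: well-posedness and lubrication approximation. Arch. Ration. Mech. Anal. \textbf{218}, 589--646 (2015).

\bibitem{K2} Kn\"upfer, H.: Well-posedness for a class of thin-film equations with general mobility in the regime of partial wetting. Arch. Ration. Mech. Anal. \textbf{218}, 1083--1130 (2015), and its erratum.

\bibitem{TC} Taranets, R., Chugunova, M.: Contact-point behaviour and uniqueness of weak solutions to the thin-film equation. arXiv:2612.00506 (2026).

\bibitem{E} Esselborn, E.: Relaxation rates for a perturbation of a stationary solution to the thin-film equation. SIAM J. Math. Anal. \textbf{48}, 349--396 (2016).

\bibitem{MMT} Majdoub, M., Masmoudi, N., Tayachi, S.: Relaxation to equilibrium in the one-dimensional thin-film equation with partial wetting. arXiv:2007.10475 (2020).

\bibitem{D} Degtyarev, S.P.: Classical solvability of the multidimensional free boundary problem for the thin film equation in the case of partial wetting. arXiv:1509.07974 (2015). Expanded version: Discrete Contin. Dyn. Syst. \textbf{37} (2017), DOI 10.3934/dcds.2017156.

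\bibitem{DL} Degtyarev, S.P.: Liouville property for solutions of the linearized degenerate thin film equation of fourth order in a halfspace. Results Math., DOI 10.1007/s00025-015-0467-x.

\bibitem{J} John, D.: On uniqueness of weak solutions for the thin-film equation. J. Differential Equations \textbf{259}, 4122--4171 (2015).

\bibitem{Se} Seis, C.: The thin-film equation close to self-similarity. Anal. PDE \textbf{11}, 1303--1342 (2018).

\bibitem{GP} Gnann, M.V., Petrache, M.: The Navier-slip thin-film equation for 3D fluid films: existence and uniqueness. J. Differential Equations \textbf{265}, 5832--5958 (2018).

\bibitem{HS} Huh, C., Scriven, L.E.: Hydrodynamic model of steady movement of a solid/liquid/fluid contact line. J. Colloid Interface Sci. \textbf{35}, 85--101 (1971).

\bibitem{KL} Koch, H., Lamm, T.: Geometric flows with rough initial data. Asian J. Math. \textbf{16}, 209--235 (2012).

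\bibitem{Si} Simon, L.: Schauder estimates by scaling. Calc. Var. Partial Differential Equations \textbf{5}, 391--407 (1997).

\bibitem{A} Angenent, S.B.: Nonlinear analytic semiflows. Proc. Roy. Soc. Edinburgh Sect. A \textbf{115}, 91--107 (1990).

\bibitem{PSZ} Pr\"uss, J., Simonett, G., Zacher, R.: On convergence of solutions to equilibria for quasilinear parabolic problems. J. Differential Equations \textbf{246}, 3902--3931 (2009).

\bibitem{So} Solonnikov, V.A.: On boundary value problems for linear parabolic systems of differential equations of general form. Proc. Steklov Inst. Math. \textbf{83}, 1--184 (1965).

\bibitem{SoG} Solonnikov, V.A.: On Green's matrices for elliptic boundary value problems. I. Trudy Mat. Inst. Steklov. \textbf{110}, 107--145 (1970).

\end{thebibliography}
\end{document}
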